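# An ETH-Tight Algorithm for Euclidean $k$-Means via Polyhedral Separators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the exact solution of Euclidean $k$-means on $n$ points, with centers allowed anywhere in $\mathbb R^d$. For every fixed $d\ge2$ and arbitrary $k$, we give a deterministic algorithm that runs in time $2^{O(n^{1-1/d})}$ and polynomial space. We prove that this exponent is optimal under the Exponential Time Hypothesis (ETH). The best previous bound was $2^{o(n)}$. In the plane we give a second algorithm, with running time $n^{O(k^{1-\varepsilon})}$ for an absolute constant $\varepsilon>0$, improving on $n^{O(k/(\log k)^{2/3})}$. All bounds omit a factor polynomial in the input length. Both algorithms view an optimal clustering as a convex polyhedron, guess only the part of it that lies along a balanced separator, and recurse.

## 1 Introduction

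Clustering by least squares is a basic task in data analysis and signal processing [16]. In the *Euclidean $k$-means* problem we are given $n$ points in $\mathbb Q^d$. We must place $k$ centers in $\mathbb R^d$ so as to minimize the sum of squared distances from the points to their nearest centers. The problem is NP-hard already in the plane [17].

Many NP-hard geometric problems, including Euclidean TSP, have complexity $2^{\Theta(n^{1-1/d})}$ under ETH [4, 5]. Cohen-Addad, de Mesmay, Rotenberg and Roytman [6] raised the question of whether clustering benefits from low dimension in a similar way. Their results concern the parameter $k$ and centers chosen from a given list. With unrestricted centers there is a further difficulty: a center may be the centroid of any of exponentially many subsets, so even one center is expensive to guess.

In terms of $k$, the classical algorithm of Inaba, Katoh and Imai [13] takes $n^{O(kd)}$ time, and Karthik and Minzer [15] ask whether this exponent can be reduced. In the plane, Bai, Fomin and Xu [2] obtained $n^{O(k/(\log k)^{2/3})}$.

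In terms of $n$, the general bound is $2^n$ [1]. Tan [20] recently achieved $2^{o(n)}$ for $d=(\log n)^{o(1)}$. For fixed $d$, that algorithm begins by enumerating subsets of $\Theta(n/\log\log n)$ points, so its exponent is $n^{1-o(1)}$ even in the plane.

**Our contribution.** We determine the complexity in terms of $n$ in every fixed dimension $d\ge2$.

- The problem can be solved in time $2^{O(n^{1-1/d})}$ and polynomial space (Theorem 4).
- Under ETH, it cannot be solved in time $2^{o(n^{1-1/d})}$ (Theorem 10).

We also obtain a polynomial saving in the exponent in terms of $k$.

- In the plane, the problem can be solved in time $n^{O(k^{1-\varepsilon})}$ (Theorem 14). The constant $\varepsilon>0$ given by our proof is very small, and we do not claim that this bound is tight.

Our starting point is the method of Dementiev, Pribytkov and Sagunov [7] for envy-free allocation of three item types. They represent the unknown solution by a convex polyhedron, enumerate its facets along a separator, and try every division of the resources between the two sides. An optimal clustering has the same kind of representation, and the resource is the number of centers.

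In [7], each facet has polynomially many possible positions. This fails for clustering, and we get around it in two ways. The first algorithm never determines the facets on the separator. It guesses only how they split the nearby points, and an exchange argument shows that there are few possibilities. The second algorithm builds a hierarchy of lists of candidate centers, each computed from the shorter ones. It then uses separators that avoid centers appearing late in the hierarchy.

**Related work.** Guessing a separator of an unknown solution goes back to Hwang, Chang and Lee [12], and was developed for Voronoi diagrams by Marx and Pilipczuk [18]. With a given list of centers it solves planar $k$-means in time $n^{O(\sqrt k)}$ [6].

Our cube separator follows Smith and Wormald [19], with concave weights as in [5]. Tan [20] observed that the centers of small clusters are well spaced. Lemma 5(b) is a version of this observation, proved by a swap of the kind used in local search [14]. Tan also treats the centers of large clusters as parameters and enumerates the cells of an arrangement. We use this device recursively, in the manner of Gusfield's bound for parametric shortest paths [11].

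Lemma 11 adapts Frederickson's divisions [9], and Section 8 ends with the integration argument of Gehring's lemma [10]. Our lower bound combines the embeddings of [5] with gadgets in the style of [17]. We know the result of [2] through its description in [20], and have not compared the techniques.

**Organization of the paper.** Section 2 fixes notation. Section 3 derives the main algorithm from a structural result, which is proved in Section 4. Section 5 contains the lower bound. Section 6 presents the planar algorithm, and Sections 7 and 8 prove the two statements on which it rests.

## 2 Preliminaries and Notation

**Points and costs.** The input is a family $P$ of $n$ points of $\mathbb Q^d$ and an integer $k\ge1$. Repeated points are allowed and are counted in $n$. The dimension $d\ge2$ is fixed, and hidden constants may depend on it. The notation $O^*$ hides a polynomial in the input length $L$.

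For $Q\subseteq P$ and a finite set $C\subseteq\mathbb R^d$, let
$$\operatorname{cost}(Q,C)=\sum_{p\in Q}\min_{c\in C}|p-c|^2 .$$
This is infinite if $C=\emptyset\ne Q$. Let $\mathrm{OPT}$ be the minimum of $\operatorname{cost}(P,C)$ over $|C|\le k$. We assume that $P$ has more than $k$ distinct points, as otherwise the problem is trivial. Thus $n\ge2$ and $\mathrm{OPT}>0$.

**Centroids.** Let $\mu(Q)$ be the centroid of $Q$. Put $\operatorname{cost}(Q)=\operatorname{cost}(Q,\{\mu(Q)\})$ and $\operatorname{cost}(\emptyset)=0$. The cost of a partition is the sum of the costs of its parts. We use the standard identities
$$\sum_{p\in Q}|p-x|^2=\operatorname{cost}(Q)+|Q|\,|\mu(Q)-x|^2,\qquad \operatorname{cost}(Q)=\frac1{|Q|}\sum_{\{p,p'\}\subseteq Q}|p-p'|^2. \tag{1}$$

**Lemma 1.** *Suppose that $P$ is assigned to an indexed family of at most $k$ centers, with total squared distance at most $\mathrm{OPT}$. Then exactly $k$ centers receive points, and each is the centroid of the points it receives. Moreover, every input point has a unique nearest center in an optimal solution.*

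*Proof.* If fewer than $k$ centers were used, a new center at a point with positive cost would bring the total below $\mathrm{OPT}$. The centroid claim follows from (1). If $p$ had two nearest centers $u\ne v$, then $v$ would be the centroid of its cluster both with and without $p$. This gives $p=v$, and likewise $p=u$, a contradiction. ∎

**The optimal clustering.** For the analysis we fix an optimal set $C^*$. Let $c(p)$ be the center nearest to $p$, and let $s_v$ be the size of the cluster of $v\in C^*$. A set $Q\subseteq P$ is *intact* if it is a union of clusters, and then $k(Q)$ denotes their number.

**Geometric interpretation.** For $v\in\mathbb R^d$ put $f_v(x)=2\langle x,v\rangle-|v|^2$. The center nearest to $p$ is the one that maximizes $f_v(p)$. The epigraph of $\max_v f_v$ is a convex polyhedron in $\mathbb R^{d+1}$, and its facets project to the Voronoi cells. In the language of [7], $p$ is an agent with valuation $(p,1)$, the center $v$ is the bundle $(2v,-|v|^2)$, and the nearest-center assignment is envy-free.

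Boxes and cubes are closed and axis-parallel. We write $B(o,t)=\{x:\|x-o\|_\infty\le t\}$, which is empty for $t<0$.

## 3 Algorithm

The algorithm tries all scalings of the input by $2^a$, for integers $|a|\le L^{O(1)}$. For each of them it runs a recursion that uses a generator `EnumerateCuts` with the following properties.

**Theorem 2.** *Let $\delta=3^{-d}/2$. There is a procedure `EnumerateCuts` which, given a set $Q\subseteq P$ of $m$ points, yields $2^{O(m^{1-1/d})}$ subsets of $Q$ in time $O^*(2^{O(m^{1-1/d})})$ and polynomial space.*

*For at least one of the scalings, the following holds. Whenever $Q$ is intact and $k(Q)\ge2$, some yielded set $X$ satisfies:*

1. *$X$ and $Q\setminus X$ are nonempty and intact;*
2. *each of them is a single cluster or has at most $(1-\delta)m$ points.*

The proof is given in Section 4.

### 3.1 Description of `ConstructClustering`

**High-level idea.** A cut that breaks no cluster leaves two independent instances. We therefore try every generated cut, together with every division of the centers between its sides.

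**Detailed description.** The procedure below returns a partition of $Q$ into at most $\ell$ parts. We call it on $(P,k)$ for every scaling, and keep the partition that is cheapest on the original input.

```
Algorithm 1: ConstructClustering(Q, ℓ)
  best ← {Q}
  if ℓ = 1 then return best
  for each X yielded by EnumerateCuts(Q) do
      Q₁ ← X;  Q₂ ← Q \ X
      for each ℓ₁ + ℓ₂ = ℓ with 1 ≤ ℓᵢ ≤ |Qᵢ| for i = 1,2 do
          if (ℓᵢ = 1 or |Qᵢ| ≤ (1−δ)|Q|) for both i then
              Π ← ConstructClustering(Q₁,ℓ₁) ∪ ConstructClustering(Q₂,ℓ₂)
              if Π is cheaper than best then best ← Π
  return best
```

### 3.2 Correctness and running time analysis

**Lemma 3.** *For the scaling of Theorem 2 and every nonempty intact $Q$, the call on $(Q,k(Q))$ returns a partition of cost at most $\operatorname{cost}(Q,C^*)$.*

*Proof.* We use induction on $k(Q)$, the case $k(Q)=1$ being clear. Otherwise, take the set $X$ of Theorem 2, with $\ell_1=k(X)$ and $\ell_2=k(Q\setminus X)$. This choice passes the test in the algorithm. By induction, the two calls return partitions of total cost at most $\operatorname{cost}(X,C^*)+\operatorname{cost}(Q\setminus X,C^*)$. ∎

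**Running time analysis.** A call with $\ell=1$ takes polynomial time. Every other recursive call loses at least a $\delta$ fraction of the points. Hence
$$T(m)\le 2^{O(m^{1-1/d})}\bigl(T((1-\delta)m)+L^{O(1)}\bigr),$$
and the exponents sum as a geometric series. The recursion has depth $O(\log n)$, and each level uses polynomial space.

**Summing up.** We obtain our main result.

**Theorem 4.** *For every fixed $d\ge2$, an optimal $k$-means clustering of $n$ points in $\mathbb Q^d$ can be computed deterministically in time $O^*(2^{O(n^{1-1/d})})$ and polynomial space.*

## 4 Enumerating Balanced Cuts

The cut of Theorem 2 will consist of the points whose *centers* lie in a suitable cube. We first extract a length scale from the optimal solution. We then show that such a cut has a short description inside each grid cell of that scale.

**The scale.** Let $R^2$ be the largest saving that one additional center could achieve:
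$$R^2=\sup_{x\in\mathbb R^d}\bigl(\mathrm{OPT}-\operatorname{cost}(P,C^*\cup\{x\})\bigr).$$
Taking $x$ to be the most expensive input point shows that $\mathrm{OPT}/n\le R^2\le \mathrm{OPT}$. Some cluster contains two distinct points, so $|\log \mathrm{OPT}|\le L^{O(1)}$. Consequently one of the scalings has $1/2\le R\le1$. We work with that scaling throughout this section.

**Lemma 5.** *The optimal solution has the following properties.*

*(a) Every point satisfies $|p-c(p)|\le1$.*

*(b) The open balls of radius $1/(4\sqrt{s_v})$ around the centers $v\in C^*$ are pairwise disjoint.*

*(c) For $0<\rho\le1$, a unit cube contains $O(\rho^{-d-2})$ points with $|p-c(p)|>\rho$.*

*Proof.* A new center at $p$ saves at least $|p-c(p)|^2$, which proves (a).

For (b), let $u\ne v$ be centers. By (1), deleting $v$ from $C^*$ and moving its cluster to $u$ raises the cost by at most $s_v|u-v|^2$. Deleting $v$ in the presence of an additional center $x$ raises the cost by no more than this. Indeed, $\min(\alpha',\xi)-\min(\alpha,\xi)\le\alpha'-\alpha$ whenever $\alpha'\ge\alpha$, and we apply this to each point. At most $k$ centers remain, so
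$$\mathrm{OPT}\le\operatorname{cost}(P,C^*\cup\{x\})+s_v|u-v|^2\qquad\text{for every }x.$$
Hence $s_v|u-v|^2\ge R^2\ge1/4$. The same holds with $s_u$ in place of $s_v$, and (b) follows.

For (c), split the cube into $O(\rho^{-d})$ parts of diameter at most $\rho/2$. A new center in one part saves at least $3\rho^2/4$ on each point of that part with $|p-c(p)|>\rho$. The total saving is at most $1$, so the part contains at most $4/(3\rho^2)$ such points. ∎

**Describing a cut locally.** We use the following class of sets.

**Definition.** A subset of $Y\subseteq P$ is *$j$-simple* if it differs in at most $j$ points from a set of the form
$$Y\cap\bigl(B^-\cup(B^+\cap W)\bigr),\qquad W=\Bigl\{x:\max_{i\le j}g_i(x)>\max_{i\le j}g'_i(x)\Bigr\}.$$
Here $B^-$ and $B^+$ are boxes, possibly empty, and $g_i,g'_i$ are real affine functions.

**Lemma 6.** *For nonempty $Y$, the $j$-simple subsets of $Y$ can be listed with $(|Y|+j)^{O(j)}$ outputs, in time $O^*((|Y|+j)^{O(j)})$ and space polynomial in $L$ and $j$.*

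*Proof.* Boxes have polynomially many traces on $Y$, and there are at most $(|Y|+1)^j$ sets of exceptions. The set $Y\cap W$ is determined by the signs of the $N=|Y|j^2$ quantities $g_i(p)-g'_l(p)$. These are linear forms in the $D=2j(d+1)$ unknown coefficients, so they realize at most $(2N+1)^D$ sign vectors. We list these vectors by depth-first search, fixing one sign at a time and testing feasibility by linear programming. ∎

For $z\in\mathbb Z^d$, let $Q_z$ be the part of $Q$ in the *cell* $z+[0,1)^d$, and put
$$M_z=\sum_{\|z'-z\|_\infty\le2}|Q_{z'}|,\qquad\text{so that}\qquad\sum_zM_z=5^dm.$$
If $Q$ is intact, Lemma 5(a) shows that the clusters meeting $Q_z$ have total size at most $M_z$. Set
$$\eta=\frac1{3(d+2)},\qquad\beta=\frac{d-2\eta}{d+2},\qquad\text{so that}\qquad\frac13<\beta<\frac d{d+2}\le1-\frac1d .$$

**Lemma 7.** *There is an integer constant $C_1$ with the following property. Let $Q$ be intact, let $B=B(o,t)$ with $t\ge0$, and let $X=\{p\in Q:c(p)\in B\}$. For every nonempty $Q_z$, the set $X\cap Q_z$ is a $j_z$-simple subset of $Q_z$, where $j_z=C_1\lceil M_z^\beta\rceil$.*

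*Proof.* Write $M=M_z$, $\rho=M^{-\eta}$ and $B^\pm=B(o,t\pm\rho)$. Call $p\in Q_z$ *near* if $|p-c(p)|\le\rho$. By Lemma 5(c), only $O(M^{1/3})$ points of $Q_z$ are not near, and we allow them as exceptions.

A near point in $B^-$ belongs to $X$, and a near point outside $B^+$ does not. Let $D$ be the set of centers of the near points in $B^+\setminus B^-$. We claim that $|D|=O(M^\beta)$.

Around each $v\in D$, take the open ball of radius $\rho_v=\min\{\rho,1/(4\sqrt{s_v})\}$. These balls are disjoint by Lemma 5(b). They lie in a cube of side $5$ around the cell, and each of their points is within $3\rho$ of one of the $2d$ hyperplanes $x_i=o_i\pm t$. Comparing volumes gives
$$\sum_{v\in D}\rho_v^d=O(\rho).$$
Thus $O(\rho^{1-d})=O(M^{1/3})$ centers have $\rho_v=\rho$. The remaining centers form a set $D'$ with $\sum_{D'}s_v^{-d/2}=O(\rho)$ and $\sum_{D'}s_v\le M$. By Hölder's inequality,
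$$|D'|\le\Bigl(\sum_{D'}s_v\Bigr)^{\frac d{d+2}}\Bigl(\sum_{D'}s_v^{-d/2}\Bigr)^{\frac2{d+2}}=O\bigl(M^{\frac d{d+2}}\rho^{\frac2{d+2}}\bigr)=O(M^\beta).$$
This proves the claim.

Let the $g_i$ be the functions $f_v$ with $v\in D\cap B$, and let the $g'_i$ be those with $v\in D\setminus B$. Pad both lists with sufficiently negative constants. For a near point $p\in B^+\setminus B^-$, the center $c(p)$ is the unique maximizer of $f_v(p)$ over $D$. Therefore $p\in W$ if and only if $c(p)\in B$. ∎

**Choosing the cube.** Given $A^-\subseteq A^+\subseteq Q$, call a cell *active* if it contains a point of $A^+\setminus A^-$.

**Lemma 8.** *There is a constant $C_2$ such that, for every intact $Q$ with $k(Q)\ge2$, some cube $B=B(o,t)$ has the following properties. The set $X=\{p\in Q:c(p)\in B\}$ satisfies conditions 1 and 2 of Theorem 2. For $A^\pm=Q\cap B(o,t\pm1)$, we have*
$$\sum_{z\text{ active}}\bigl\lceil M_z^{1-1/d}\bigr\rceil\le C_2\,m^{1-1/d}.\tag{2}$$

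*Proof.* Place mass $s_v$ at the center $v$ of each cluster of $Q$. Let $B(o,t_0)$ be a smallest cube of mass at least $\delta m$, and consider $t\in[t_0,2t_0]$.

If $t_0=0$, then $X$ is a single cluster with at least $\delta m$ points. If $t_0>0$, then $B(o,2t_0)$ is covered by $3^d$ cubes of radius $2t_0/3$. Each has mass less than $\delta m$, so $\delta m\le|X|\le m/2$. In both cases, conditions 1 and 2 hold for every such $t$.

If $t_0<1$, only $O(1)$ cells are active, and (2) is immediate. Otherwise choose $t$ uniformly in $[t_0,2t_0]$. Only $O(t_0^d)$ cells can be active, each with probability at most $3/t_0$. By Hölder's inequality, the expected value of the left side of (2) is at most
$$\frac6{t_0}\cdot O(t_0^d)^{1/d}\cdot(5^dm)^{1-1/d}=O(m^{1-1/d}).\qquad∎$$

The generator is now as follows.

```
Algorithm 2: EnumerateCuts(Q)
  for each pair A⁻ ⊆ A⁺ of traces of boxes on Q that satisfies (2) do
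      for each choice of a j_z-simple set X_z ⊆ Q_z in every active cell z do
          yield (⋃ X_z) ∪ {p ∈ A⁻ : the cell of p is not active}
```

**Correctness.** Take the cube and the sets $X,A^\pm$ of Lemma 8. Lemma 5(a) gives $A^-\subseteq X\subseteq A^+$, so $X$ agrees with $A^-$ outside the active cells. Inside each active cell, $X$ is $j_z$-simple by Lemma 7. Hence $X$ is yielded.

**Running time.** There are polynomially many pairs $A^\pm$. By Lemma 6 and the strict inequality $\beta<1-1/d$, an active cell contributes
$$2^{O(M_z^\beta\log(2M_z))}=2^{O(M_z^{1-1/d})}$$
choices. By (2), the product over the active cells is $2^{O(m^{1-1/d})}$. This bound holds for every $Q$ and every scaling. The choices are generated one at a time, in polynomial space. Theorem 2 follows. ∎

## 5 Matching the Running Time from Below

A *grid drawing* of a graph maps its vertices to distinct grid nodes and its edges to internally disjoint grid paths. We use the following result of de Berg et al. For $d=2$ it is their bound for Grid Embedded SAT. For $d\ge3$ it is their cube wiring theorem applied to sparse formulas.

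**Theorem 9 ([5]).** *Fix $d\ge2$. Consider CNF formulas with at most three literals per clause and at most three occurrences per variable, given with a drawing of the incidence graph in the grid $[N]^d$. Under ETH, their satisfiability cannot be decided in time $2^{o(N^{d-1})}$.*

**Theorem 10.** *For every fixed $d\ge2$, Euclidean $k$-means has no algorithm with running time $O^*(2^{o(n^{1-1/d})})$, unless ETH fails.*

The rest of this section proves Theorem 10.

**Preparing the drawing.** Eliminate pure literals repeatedly. Each remaining variable has one sign that occurs once, and another that occurs once or twice.

Refine the grid by a constant factor, and replace each variable node by a unit grid square parallel to the first two axes. Reroute the incident paths near the square so that they end at distinct corners, called *ports*, and otherwise avoid its corners. Two occurrences of the same sign receive adjacent corners. In the plane, either cyclic order of three ports can be realized by reflection. There are finitely many local configurations, so a constant refinement suffices.

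Finally, double all coordinates. Up to symmetry, each square now has corners $(0,0),(2,0),(0,2),(2,2)$. The ports of one sign lie on its bottom side, and the port of the other sign lies on its top side.

**A covering problem.** The *demands* are the centers of the squares and the doubled nodes of the paths, including ports and clause nodes. There are two kinds of *switches*, each with two states.

- A *straight* switch sits at the midpoint $x$ of each doubled path edge. If the edge has unit direction $e$, the switch covers either $x+e$ or $x-e$.
- A *cross* switch sits at each of the points $x=(1,0)$ and $x=(1,2)$ of each square. It covers either both of $x\pm e_1$ or both of $x\pm e_2$.

We claim that all demands can be covered if and only if the formula is satisfiable. One cross switch of each square is needed for its center. The other can then cover the ports of one sign, which represents the true literal. A path has as many switches as it has demands other than its clause node. It can therefore cover these demands and the clause node exactly when its port is covered by a cross switch. This proves the claim.

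Demands have even coordinate sum and switches have odd coordinate sum. So two demands, or two switches, are at distance at least $\sqrt2$.

**The instance.** We create the following points and give each location a *price*. The price of a location is counted once, regardless of the number of copies.

| Object at $x$ | Locations | Copies of each | Price of each |
|---|---|---|---|
| straight switch | ends $4x\pm e$ | 80 | 100 |
| straight switch | middle $4x$ | 80 | 40 |
| cross switch | corners $4x\pm e_1\pm e_2$ | 40 | 90 |
| demand | $4x$ | 1 | $80/9$ |

Let $k$ be twice the number of switches. Then $n=O(N^d)$. By Lemma 1, an optimal clustering has exactly $k$ clusters and keeps the copies of each location together.

For a set $K$ of locations, taken with all their copies, define
$$\operatorname{slack}(K)=\operatorname{cost}(K)+100-\operatorname{price}(K).$$
A partition into $k$ such sets has cost $\nu+\sum_K\operatorname{slack}(K)$, where $\nu=\operatorname{price}(P)-100k$.

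**Sets without demands.** Inside one switch, direct computation gives the following values.

| Straight switch | Slack | Cross switch | Slack |
|---|---|---|---|
| one end | 0 | one corner | 10 |
| an end and the middle | 0 | one side | 0 |
| the middle | 60 | a diagonal | 80 |
| both ends | 60 | three corners | $130/3$ |
| all three | 20 | all four | 60 |

The empty set has slack $100$. Suppose that a set meets $g\ge2$ switches. Its $g$ parts have at least $40$ points each, and their centroids are at mutual distance at least $2\sqrt2$. By (1), its cost exceeds the total cost of the parts by at least $160(g-1)$. Its slack is therefore at least $60(g-1)$.

Thus every set without demands has slack at least $10$, except for the three types with slack $0$.

**Sets with demands.** Let $K=A\cup D$, where $A$ has no demands and $D$ consists of $t\ge1$ demand points. By (1), $\operatorname{cost}(D)\ge16(t-1)$, so
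$$\operatorname{slack}(K)\ge\operatorname{slack}(A)+7t-16 .$$
This is at least $1$ unless $\operatorname{slack}(A)=0$ and $t\le2$. In that case $|A|\ge80$, and (1) gives
$$\operatorname{cost}(K)-\operatorname{cost}(A)\ge\frac{|A|}{|A|+t}\sum_{p\in D}|p-\mu(A)|^2,$$
with equality for $t=1$.

If $A$ is an end or a side, then $|A|=80$ and $\mu(A)=4x+u$ for a signed coordinate vector $u$. The point $4(x+u)$ is at distance $3$ from $\mu(A)$, and adding it alone gives slack exactly $0$. In every other case, a demand point is at distance at least $7/2$ from $\mu(A)$. The slack is then at least
$$\tfrac{80}{81}\cdot\tfrac{49}4-\tfrac{80}9>1\quad(t=1),\qquad\tfrac{80}{82}\bigl(9+\tfrac{49}4\bigr)-\tfrac{160}9>1\quad(t=2).$$

**Correctness.** Every slack is either $0$ or at least $1$. If $\mathrm{OPT}<\nu+1$, then all optimal clusters have slack $0$. Each straight switch is then split into one end and the rest, and each cross switch into two opposite sides. These splits define states of the switches, and each demand is covered by the switch whose cluster it joins.

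Conversely, covering states give a partition into $k$ sets of slack $0$. Hence $\mathrm{OPT}=\nu$ if the formula is satisfiable, and $\mathrm{OPT}\ge\nu+1$ otherwise. Since $n^{1-1/d}=O(N^{d-1})$, Theorem 10 follows from Theorem 9. ∎

Repeated points are not essential here. Moving every point by at most $\xi$ changes $\sqrt{\mathrm{OPT}}$ by at most $\xi\sqrt n$. An inverse-polynomial perturbation therefore makes the points distinct and preserves a gap.

## 6 Algorithm for Few Clusters in the Plane

From now on $d=2$, and no scaling is used. For a function $a$ and a set $U$, write $a(U)=\sum_{v\in U}a(v)$.

A subset of $P$ has *complexity at most $j$* if it is the symmetric difference of at most $j$ sets, each the intersection of $P$ with three closed half-planes. Half-planes have $O(n^2)$ traces on $P$, so these subsets can be listed in time $O^*(n^{O(j)})$. The next lemma is proved in Section 7.

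**Lemma 11.** *There is an absolute integer $h$ with the following property. Let $V\subseteq\mathbb R^2$ be finite and nonempty, let $a:V\to[1,\theta]$, and put $\Psi=\sum_{v\in V}a(v)^2$. Then there are a partition $P=P_1\sqcup\dots\sqcup P_t$, with empty parts allowed, and a cover $V=V_1\cup\dots\cup V_t$ such that, for $\partial_i=V_i\cap\bigcup_{j\ne i}V_j$:*

1. *every $p\in P_i$ has a nearest point of $V$ in $V_i$;*
2. *$\sum_{v\in V_i}a(v)^2\le h\theta^2$ for every $i$;*
3. *$t=O(1+\Psi/\theta^2)$ and $\sum_ia(\partial_i)=O(\Psi/\theta)$;*
4. *$P_i$ has complexity $O(1+|\partial_i|)$.*

### 6.1 Description of `Envelope`

**High-level idea.** We construct lists $\Lambda_1\subseteq\Lambda_2\subseteq\cdots$ of centroids of subsets of $P$, with $|\Lambda_j|\le n^j$. The *rank* $r(v)$ of a point $v$ is the least $j$ with $v\in\Lambda_j$, or $\infty$ if there is none. Guessing $v$ costs a factor of $n^{r(v)}$.

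The procedure `Envelope` runs a separator recursion that guesses centers from the lists. It also carries $q\le h$ *floating* centers $y=(y_1,\dots,y_q)$, whose positions remain variables. It returns a small family of partial solutions that contains a good one for every $y$. The sets of points served by the floating centers are then used to build the later lists.

**Profiles.** Let $Q\subseteq P$, let $Z$ be a set of fixed centers, and let $\ell\ge0$. A *profile* for $(Q,Z,\ell)$ is a tuple $\pi=(X;F_1,\dots,F_q)$. Here $X$ is a set of at most $\ell$ new centers, and the *fragments* $F_i$ are disjoint subsets of $Q$. Its value is
$$\operatorname{val}_\pi(y)=\operatorname{cost}\Bigl(Q\setminus\bigcup_iF_i,\;Z\cup X\Bigr)+\sum_{i=1}^q\sum_{p\in F_i}|p-y_i|^2 .$$
We require the value to be finite, so it is a polynomial of degree at most two in $y$. The coordinatewise union of profiles on disjoint point sets has value at most the sum of their values.

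**Overlay.** Let $\mathcal F_1,\dots,\mathcal F_t$ be families of at most $M$ profiles each, on disjoint point sets. Consider the differences between the values of two profiles in the same family. For each sign vector that these differences realize on $\mathbb R^{2q}$, the procedure `Overlay` selects the first minimizer in each family and outputs their union. It outputs nothing if a family is empty, and it outputs the empty profile if $t=0$.

For fixed $D$, any $N\ge1$ rational polynomials of degree at most two in $D$ variables realize $O(N^D)$ sign vectors, which can be listed in polynomial time [3]. So `Overlay` has $O(1+(tM^2)^{2h})$ outputs. If no family is empty, then for every $y$ some output has value at most $\sum_i\min_{\pi\in\mathcal F_i}\operatorname{val}_\pi(y)$.

**Detailed description.** In the pseudocode, $\kappa$ is an absolute constant, fixed in the proof of Lemma 12. The number $q$ stays the same throughout the recursion.

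```
Algorithm 3: Envelope(Q, Z, ℓ, b)
  if b < 1 then
      return the Overlay, over p ∈ Q, of the families of all profiles for ({p}, Z, 0)
  for each S ⊆ Λ_⌊b⌋ with r(S) ≤ κb,
      each partition P₁,…,P_t of P with t ≤ κ and all complexities ≤ κb,
      and all ℓ₁,…,ℓ_t ≥ 0 with |S| + Σℓᵢ ≤ ℓ do
          𝓕ᵢ ← Envelope(Q ∩ Pᵢ, Z ∪ S, ℓᵢ, b/(8h))   for i = 1,…,t
          output each profile of Overlay(𝓕₁,…,𝓕_t), with S added to its new centers
```

### 6.2 Correctness and running time analysis

**Lemma 12.** *Let $b\ge1/(8h)$, and suppose that $|\Lambda_j|\le n^j$ for all $j\le b$.*

*(a) Let $I$ be a set with $|I|\le\ell$ and $\sum_{v\in I}r(v)^2\le b^2$. For every $y$, `Envelope` outputs a profile whose value at $y$ is at most $\operatorname{cost}(Q,Z\cup I\cup\{y_1,\dots,y_q\})$, provided this cost is finite.*

*(b) `Envelope` outputs $n^{O(b)}$ profiles in time $O^*(n^{O(b)})$. The constants are absolute and do not depend on how the lists are defined.*

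*Proof.* (a) If $b<1$, then $I=\emptyset$, and the claim is the guarantee of `Overlay`. Otherwise put $\theta=b/(8h^{3/2})$ and $V=\{v\in I:r(v)\le\theta\}$. Then $r(I\setminus V)\le b^2/\theta=O(b)$.

If $V=\emptyset$, take $S=I$, $t=1$, $P_1=P$ and $I_1=\emptyset$. If not, apply Lemma 11 to $V$ with $a=r$, and take
$$S=(I\setminus V)\cup\bigcup_i\partial_i,\qquad I_i=V_i\setminus\partial_i .$$
Set $\ell_i=|I_i|$. We have $t=O(1)$ and $r(S)=O(b)$, and every $P_i$ has complexity $O(b)$. Every member of $I$ has rank at most $b$. So the algorithm considers this choice if $\kappa$ is a large enough absolute constant.

Each $p\in P_i$ has the same distance to $I$ as to $S\cup I_i$. Also $\sum_{v\in I_i}r(v)^2\le h\theta^2=(b/(8h))^2$. Induction on the recursion depth and the guarantee of `Overlay` now give (a).

(b) To choose $S$, first choose its sequence of ranks, in at most $2^{\kappa b}$ ways. Then choose its points, in at most $n^{\kappa b}$ ways. The whole loop therefore has $n^{O(b)}$ iterations.

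Let $M(b)\ge1$ bound the number of outputs. For an absolute constant $c$ we may take $M(b)\le n^c$ when $b<1$, and
$$M(b)\le n^{cb}\,M\bigl(b/(8h)\bigr)^{4h}\qquad\text{when }b\ge1 .$$
Since $cb+4hcb\le8hcb$, induction gives $M(b)\le n^{8hcb}$ for all $b\ge1/(8h)$.

The running time satisfies $T(b)\le n^{O(b)}\bigl(T(b/(8h))+L^{O(1)}\bigr)$, which gives the stated bound. All fixed and new centers that we use are centroids of subsets of $P$, so all coefficients have polynomial bit length. ∎

**Constructing the lists.** For an integer $b\ge1$, let $\Phi_b$ consist of all fragments of all profiles output by $\texttt{Envelope}(Q,Z,\ell,b)$. Here we range over all $q\le h$, all $\ell\le k$, all $Q$ of complexity at most $b$, and all $Z\subseteq\Lambda_b$ with $r(Z)\le b$.

By Lemma 12, there is an absolute integer $c_1\ge1$ such that $|\Phi_b|\le n^{c_1b}$, provided the lists up to $\Lambda_b$ obey their size bounds. Put $c_2=c_1+1$, and define
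$$\Lambda_j=\Bigl\{\mu(F_1\cup\dots\cup F_g)\;:\;F_i\in\Phi_{b_i},\ \ \textstyle\sum_ib_i\le j/c_2,\ \ \bigcup_iF_i\ne\emptyset\Bigr\}.\tag{3}$$
This definition uses only earlier lists. The lists are nested, and $\Lambda_1=\emptyset$. By induction, $|\Lambda_j|\le2^{j/c_2}n^{c_1j/c_2}\le n^j$. All lists up to $\Lambda_j$ can be computed in time $O^*(n^{O(j)})$.

The next statement, proved in Section 8, says that the optimal centers appear early.

**Theorem 13.** *There are absolute constants $C_3$ and $\varepsilon\in(0,1/2)$ such that $\bigl(\sum_{v\in C^*}r(v)^2\bigr)^{1/2}\le C_3k^{1-\varepsilon}$.*

**Summing up.** Compute the lists up to $b=\lceil C_3k^{1-\varepsilon}\rceil$, and run $\texttt{Envelope}(P,\emptyset,k,b)$ with $q=0$. By Lemma 12(a) with $I=C^*$, the best output is an optimal set of centers.

**Theorem 14.** *There is an absolute constant $\varepsilon>0$ such that an optimal $k$-means clustering of $n$ points in $\mathbb Q^2$ can be computed deterministically in time $O^*(n^{O(k^{1-\varepsilon})})$.*

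## 7 Dividing the Sites

In this section we prove Lemma 11. For $d=2$, the polyhedron of Section 2 lies in $\mathbb R^3$, so the adjacency graph of its facets is planar. We need a separator theorem that allows vertex costs.

**Theorem 15 (Djidjev [8]).** *There is an integer $\sigma\ge1$ with the following property. The vertices of a planar graph with nonnegative costs $a$ and nonnegative weights $w$ can be partitioned into $A,S,B$ so that no edge joins $A$ to $B$, each of $A$ and $B$ has at most $2/3$ of the total weight, and $a(S)\le\sigma\bigl(\sum_va(v)^2\bigr)^{1/2}$.*

**Construction of the tiles.** Add three distant auxiliary sites whose triangle encloses $V\cup P$, and perturb all sites slightly. We may assume that no three sites are collinear, no four are cocircular, and no site is an input point. We may also assume that each $p\in P$ has a unique nearest site, which is the perturbed copy of a nearest point of $V$. Let $G$ be the Delaunay triangulation of the sites.

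For each edge $e=uv$ of $G$, choose a point $m_e$ in the relative interior of the dual Voronoi edge, so that the segments $um_e$ and $vm_e$ avoid $P$. Let $\tau$ be a Delaunay triangle with dual Voronoi vertex $o_\tau$. Its *tile* is the union of the six triangles $v\,m_e\,o_\tau$ with $v\in e\subset\tau$. This is a hexagon bounded by the six segments $vm_e$.

The tiles have disjoint interiors and cover the Voronoi cells of $V$. The tile of $\tau$ lies within the cells of the three vertices of $\tau$. Hence each input point lies in exactly one tile, and its nearest site is a vertex of the corresponding triangle.

**The division.** Put $w(v)=a(v)^2$ and $h=108\sigma^2$. Start with the single set $V$. While some current set $U$ has weight $\omega=w(U)>h\theta^2$, apply Theorem 15 to $G[U]$, and replace $U$ by $A\cup S$ and $B\cup S$. We have $w(S)\le\theta\sigma\sqrt\omega<\omega/10$, so the process terminates. The weights $\omega_1,\omega_2$ of the two new sets satisfy
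$$\omega_i\ge\omega/3,\qquad \omega\le\omega_1+\omega_2\le\omega+\theta\sigma\sqrt\omega,\qquad\text{and hence}\qquad\sqrt{\omega_1}+\sqrt{\omega_2}\ge\tfrac43\sqrt\omega .$$

Let $V_1,\dots,V_t$ be the final sets. Every clique of $G[U]$ survives in one of the two new sets. So the non-auxiliary vertices of each Delaunay triangle lie in a common $V_i$, and we assign the triangle to one such $i$. Let $P_i$ consist of the input points in the tiles assigned to $i$. Properties 1 and 2 hold by construction.

**Cost of the separators.** We claim that the separators used to divide a set of weight $\omega\ge36\sigma^2\theta^2$ have total cost at most $\omega/\theta-6\sigma\sqrt\omega$. For a final set, this expression is nonnegative. Otherwise both new sets have weight at least $36\sigma^2\theta^2$, and induction bounds the total by
$$\sigma\sqrt\omega+\frac{\omega+\theta\sigma\sqrt\omega}\theta-8\sigma\sqrt\omega=\frac\omega\theta-6\sigma\sqrt\omega .$$
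So all separators together cost at most $\Psi/\theta$.

A vertex that lies in $g$ final sets lies in $g-1$ separators. Therefore $\sum_ia(\partial_i)\le2\Psi/\theta$ and $\sum_iw(V_i)\le2\Psi$. If $t>1$, every final set has weight at least $36\sigma^2\theta^2$. This proves property 3.

**Complexity of the parts.** Consider the union of the tiles assigned to $i$. Its boundary consists of the segments $vm_e$ for the edges $e$ that have exactly one incident triangle assigned to $i$. Each endpoint of such an edge is auxiliary or belongs to $\partial_i$. By planarity, there are at most $3(|\partial_i|+3)$ such edges.

Join each boundary segment to a common generic apex, forming a triangle. Count the crossings of the boundary with the ray from an input point directed away from the apex. This shows that the point belongs to $P_i$ if and only if it lies in an odd number of these triangles. Property 4 follows, and Lemma 11 is proved. ∎

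## 8 Bounding the Ranks

It remains to prove Theorem 13. We first bound the large ranks in terms of the truncated ones.

**Lemma 16.** *There is an absolute constant $C_4\ge1$ such that, for every real $\theta\ge1$,*
$$\sum_{v\in C^*:\;r(v)>\theta}r(v)\;\le\;\frac{C_4}\theta\sum_{v\in C^*}\min\{r(v),\theta\}^2 .\tag{4}$$

*Proof.* Let $H=\{v\in C^*:r(v)>\theta\}$, where infinite ranks are allowed. We may assume that $H\ne\emptyset$. Apply Lemma 11 to $C^*$ with $a=\min\{r,\theta\}$, and note that $\Psi\ge\theta^2$. Split each $V_i$ into
$$H_i=V_i\cap H,\qquad Z_i=\partial_i\setminus H,\qquad I_i=V_i\setminus(H\cup\partial_i).$$
Property 2 gives $|H_i|\le h$. By properties 2 and 4, there is a positive integer $b_i=O(\theta+a(\partial_i))$ such that $P_i$ has complexity at most $b_i$, $r(Z_i)\le b_i$, and $\sum_{v\in I_i}r(v)^2\le b_i^2$.

The call $\texttt{Envelope}(P_i,Z_i,|I_i|,b_i)$ with $|H_i|$ floating centers is one of the calls that define $\Phi_{b_i}$. Place the floating centers at the points of $H_i$. By Lemma 12(a), the call outputs a profile $\pi_i$ whose value there is at most
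$$\operatorname{cost}(P_i,V_i)=\operatorname{cost}(P_i,C^*).$$

Each $I_i$ is disjoint from every $V_j$ with $j\ne i$. We may therefore replace every $I_i$ simultaneously by the new centers of $\pi_i$, and assign the points of $P_i$ as $\pi_i$ prescribes. This uses at most $k$ centers and costs at most $\mathrm{OPT}$.

A center $v\in H$ now receives the union of its fragments in the profiles $\pi_i$ with $v\in H_i$. By Lemma 1, this union is nonempty and its centroid is $v$. Definition (3) then gives
$$r(v)\le c_2\sum_{i:\,v\in H_i}b_i .$$
Summing over $H$ and using property 3, we get $r(H)\le c_2h\sum_ib_i=O(t\theta+\Psi/\theta)=O(\Psi/\theta)$. ∎

**Main argument.** Every rank exceeds $1$, because $\Lambda_1=\emptyset$. Taking $\theta=1$ in (4) shows that all ranks in $C^*$ are finite and that $r(C^*)\le C_4k$.

Put $\gamma=1/(6C_4)$. Multiply (4) by $\theta^{\gamma-1}$ and integrate over $\theta\ge1$. A center of rank $r$ contributes $(r^{1+\gamma}-r)/\gamma$ to the left side. To the right side it contributes
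$$C_4\Bigl(\int_1^r\theta^\gamma\,d\theta+r^2\int_r^\infty\theta^{\gamma-2}\,d\theta\Bigr)\le C_4\Bigl(\frac1{1+\gamma}+\frac1{1-\gamma}\Bigr)r^{1+\gamma}\le3C_4\,r^{1+\gamma}.$$
Since $3C_4\gamma=1/2$, rearranging gives
$$\sum_{v\in C^*}r(v)^{1+\gamma}\le2\,r(C^*)\le2C_4k .$$
The $\ell_2$ norm of a vector is at most its $\ell_{1+\gamma}$ norm. Theorem 13 follows with $\varepsilon=\gamma/(1+\gamma)$. ∎

## 9 Conclusion

We have shown that, under ETH, Euclidean $k$-means with unrestricted centers has complexity $2^{\Theta(n^{1-1/d})}$ in every fixed dimension $d\ge2$. In the plane, the exponent of $n$ can also be made polynomially smaller than $k$. In both algorithms, the precision of the coordinates affects only a polynomial factor of the running time.

**Open problems and future directions.**

- **The planar exponent.** What is the infimum of the numbers $\alpha$ for which planar $k$-means can be solved in time $O^*(n^{O(k^\alpha)})$? Theorem 14 shows that it is below $1$. Theorem 10 shows that it is at least $1/2$ under ETH.
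- **Weights.** Theorem 4 counts points with multiplicity. Does the same bound hold for $n$ points with weights written in binary?
- **Other objectives.** Both algorithms rely on properties of centroids. Can comparable bounds be proved for high-precision $k$-median, or for $k$-means with prescribed cluster sizes?

## References

[1] E. Aman, Karthik C. S., S. Punna. On connections between $k$-coloring and Euclidean $k$-means. ESA 2024.

[2] Bai, Fomin, Xu. An exact algorithm for planar Euclidean $k$-means, 2026, as reported in [20].

[3] S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, 2006.

[4] M. de Berg, H. L. Bodlaender, S. Kisfaludi-Bak, S. Kolay. An ETH-tight exact algorithm for Euclidean TSP. FOCS 2018.

[5] M. de Berg, H. L. Bodlaender, S. Kisfaludi-Bak, D. Marx, T. C. van der Zanden. A framework for exponential-time-hypothesis-tight algorithms and lower bounds in geometric intersection graphs. *SIAM J. Comput.* 49, 2020.

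[6] V. Cohen-Addad, A. de Mesmay, E. Rotenberg, A. Roytman. The bane of low-dimensionality clustering. SODA 2018.

[7] Y. Dementiev, F. Pribytkov, D. Sagunov. Subexponential algorithm for high multiplicity fair division of mixed instances via stereometry. arXiv:2607.09327, 2026.

[8] H. Djidjev. Partitioning planar graphs with vertex costs: algorithms and applications. *Algorithmica* 28:51–75, 2000.

[9] G. N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. *SIAM J. Comput.* 16, 1987.

[10] F. W. Gehring. The $L^p$-integrability of the partial derivatives of a quasiconformal mapping. *Acta Math.* 130, 1973.

[11] D. Gusfield. *Sensitivity Analysis for Combinatorial Optimization*. PhD thesis, UC Berkeley, 1980.

[12] R. Z. Hwang, R. C. Chang, R. C. T. Lee. The searching over separators strategy to solve some NP-hard problems in subexponential time. *Algorithmica* 9, 1993.

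[13] M. Inaba, N. Katoh, H. Imai. Applications of weighted Voronoi diagrams and randomization to variance-based $k$-clustering. SoCG 1994.

[14] T. Kanungo, D. M. Mount, N. S. Netanyahu, C. D. Piatko, R. Silverman, A. Y. Wu. A local search approximation algorithm for $k$-means clustering. *Comput. Geom.* 28, 2004.

[15] Karthik C. S., D. Minzer. Almost optimal lower bounds under Almost ETH for approximating Euclidean $k$-means. arXiv:2611.14892, 2026.

[16] S. Lloyd. Least squares quantization in PCM. *IEEE Trans. Inf. Theory* 28, 1982.

[17] M. Mahajan, P. Nimbhorkar, K. Varadarajan. The planar $k$-means problem is NP-hard. *Theor. Comput. Sci.* 442, 2012.

[18] D. Marx, M. Pilipczuk. Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. ESA 2015.

[19] W. D. Smith, N. C. Wormald. Geometric separator theorems and applications. FOCS 1998.

[20] J. Tan. Subexponential algorithms for continuous Euclidean $k$-means in subpolylogarithmic dimension. arXiv:2611.25305, 2026.
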